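# Fluctuation-induced first-order transition for 4-dimensional anisotropic $\varphi^4$ spins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$-component spins on $\mathbb Z^4$ with nearest-neighbour coupling and single-site potential $gp(\varphi)+\frac12\nu|\varphi|^2$, where $p$ is a positive quartic form with an irreducible symmetry group. Landau theory predicts a continuous transition for every such $p$. We prove that there is a first-order transition, for all small $g$, whenever the one-loop flow of $p$ loses positivity at a finite time $s_*$. The spontaneous magnetisation jumps by an amount of order $g^{-1/2}e^{-8\pi^2s_*/g}$, and the latent heat has the order of its square. This establishes the Coleman–Weinberg mechanism for scalar lattice fields. It applies, for example, to arbitrarily weak cubic anisotropy of one sign when $n\ge4$. The proof uses a renormalisation group step that remains valid as the quartic interaction degenerates.

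## 1 Introduction and main results

### 1.1 Introduction

Much is known about the critical behaviour of the weakly coupled 4-dimensional $|\varphi|^4$ model. For one component, the renormalisation group analysis of [15] was followed by proofs of logarithmic corrections for the susceptibility and correlation length [18] and for the critical isotherm [22]. For $O(n)$ symmetry, the method of [11] gave the susceptibility and specific heat [5], the correlation length of every finite order [7], and torus scaling limits [23]. For one component, the scaling limit is Gaussian at every coupling [1]. In all these models there is one quartic coupling constant, and fluctuations alter the mean-field picture only by logarithms.

Renormalisation group theory makes a more drastic prediction when there are several quartic couplings. The flow can then carry the interaction out of the cone of positive forms. In that case the transition should be of first order, although mean-field theory says that it is continuous. This is the mechanism of Coleman and Weinberg [12]. In statistical mechanics it is called a fluctuation-induced first-order transition, and it has been invoked for superconductors [17], anisotropic magnets [2, 26] and the chiral transition [24].

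We prove this prediction for all weakly coupled scalar models with an irreducible symmetry group whose one-loop flow leaves the cone, and we determine the size of the discontinuity up to constants. We know of no earlier proof for any such model. In the standard rigorous examples of first-order transitions, such as [8, 20], the competition between phases is visible at the lattice scale or in mean-field theory. Here it first appears at a length exponentially large in $1/g$.

### 1.2 Definition of the model

Let $L$ be an even integer, eventually fixed large, and let $\Lambda=\mathbb Z^4/L^N\mathbb Z^4$. For unit vectors $e$, set $\nabla^ef_x=f_{x+e}-f_x$ and $\Delta=\sum_{|e|=1}\nabla^e$.

Let $p$ be a homogeneous quartic polynomial on $\mathbb R^n$ with $p(y)>0$ for $y\ne0$, and let $\mathsf G\subset O(n)$ be its symmetry group. *We assume that only scalar matrices commute with $\mathsf G$.* Then $|y|^2$ spans the invariant quadratic forms. For $g>0$, $\nu\in\mathbb R$, $h\in\mathbb R^n$ and $\varphi:\Lambda\to\mathbb R^n$, let
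$$H_{\nu,h}(\varphi)=\sum_{x\in\Lambda}\Big(gp(\varphi_x)+\tfrac12\nu|\varphi_x|^2+\tfrac12\varphi_x\cdot(-\Delta\varphi)_x-h\cdot\varphi_x\Big).$$
We write $\langle\cdot\rangle_{\nu,h}$ for the Gibbs expectation and $\bar\varphi=|\Lambda|^{-1}\sum_x\varphi_x$. The *pressure*
$$\Pi(\nu,h)=\lim_{N\to\infty}|\Lambda|^{-1}\log\int e^{-H_{\nu,h}(\varphi)}d\varphi$$
exists and does not depend on $L$ [21]. It is convex, and even in $h$. The *latent heat* and *spontaneous magnetisation* are
$$\mathsf E(\nu)=\partial_\nu^+\Pi(\nu,0)-\partial_\nu^-\Pi(\nu,0),\qquad M(\nu)=\lim_{r\downarrow0}\,\max_{|h|=r}\frac{\Pi(\nu,h)-\Pi(\nu,0)}r .$$

With $p''$ denoting the Hessian, the *one-loop flow* is
$$\partial_sp_s(y)=-\tfrac14\operatorname{tr}\big(p_s''(y)^2\big),\qquad p_0=p. \tag{1.1}$$
It exists as long as $p_s\ge0$, since $p_s$ decreases in $s$. Let $s_*\in(0,\infty]$ be the first time at which $p_s$ vanishes somewhere on the unit sphere. For the $O(n)$ model, $p=\frac14|y|^4$, we have $p_s=p/(1+(n+8)s)$ and $s_*=\infty$.

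### 1.3 Main result

**Theorem 1.1.** *Suppose that $s_*<\infty$, and let $M_g=g^{-1/2}e^{-8\pi^2s_*/g}$. There are $c,C>0$, depending only on $p$, with the following property. For every $\varepsilon>0$ and all sufficiently small $g>0$ (depending on $p,\varepsilon$), there is $\nu_t=O(g)$ such that*
$$cM_g^2\le\mathsf E(\nu_t)\le CM_g^2,$$
*and*
$$cM_g\le M(\nu)\le CM_g\quad\text{for }\ \nu_t-cg^2M_g^2\le\nu\le\nu_t,$$
$$M(\nu)\le\varepsilon M_g\quad\text{for }\ \nu_t<\nu\le\nu_t+cg^2M_g^2 .$$

Thus both the energy density and the spontaneous magnetisation are discontinuous at $\nu_t$. The hypothesis concerns a finite-dimensional ordinary differential equation. We verify it in Appendix A for two standard families.

**Corollary 1.2.** *Theorem 1.1 applies to the following forms, whenever they are positive.*

(a) *Cubic anisotropy: $p=\frac u4|y|^4+\frac v4\sum_iy_i^4$ with $n\ge2$, if $u<0$, or if $v<0$ and $3v<(n-4)u$. For $n\ge4$ this includes every $v<0$.*

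(b) *Real $m\times m$ matrices: $p=\frac u4(\operatorname{tr}y^Ty)^2+\frac v4\operatorname{tr}(y^Tyy^Ty)$ with $m\ge3$, for every $v\neq0$.*

So for $n\ge4$, an arbitrarily weak anisotropy of the model of [5, 7] produces a first-order transition. We do not prove that $M$ vanishes identically above $\nu_t$, and we do not treat the case $s_*=\infty$.

The framework of the proof is that of Brydges and Slade [9, 11]: finite range decomposition, polymer activities, localisation, and a regulator built from second derivatives. We also use analyticity in a strip, as in [15], and extraction by exponentiation, as in [10]. The use of the infrared bound to exclude intermediate phases follows Biskup and Chayes [8].

There are two new ingredients. The first is a norm adapted to the valleys of the quartic form. Earlier methods need the form to be of order $g$ in all directions, whereas this norm allows its minimum to fall to order $g^2$. The second is a way to pass the point where positivity is lost. We add a stabilising quartic term, continue the flow, and then remove the term, whose value is essentially determined by $\bar\varphi$.

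## 2 Proof of main result

We deduce Theorem 1.1 from bounds on a constrained pressure. From now on $s_*<\infty$.

**Proposition 2.1.** *There are $L,c,C$, depending only on $p$, such that the following holds. Fix $k_{\max}\in\mathbb N$ and $0<t_-<t_+$. For small $g$ there exist*

- *numbers $\nu_*=O(g)$, $a\in[c,C]$ and $\ell_*\in[ce^{8\pi^2s_*/g},Ce^{8\pi^2s_*/g}]$,*
- *an affine function $u(\nu)$,*
- *functions $\chi_N(\varphi)\in[0,1]$ that do not depend on $\nu,h$,*

*with the properties below. Set $M_*=g^{-1/2}\ell_*^{-1}$, $\nu=\nu_*+tg/(a\ell_*^2)$, $h'=\ell_*^4M_*|h|$, and for $I\subset[0,\infty)$,*
$$\Phi_I(t,h)=\ell_*^4\Big(u(\nu)+\limsup_{N\to\infty}|\Lambda|^{-1}\log\int\chi_N\,\mathbb 1_{|\bar\varphi|/M_*\in I}\,e^{-H_{\nu,h}}d\varphi\Big).$$
*Then, uniformly in $t\in[t_-,t_+]$ and $1\le k\le k_{\max}$, with $o(1)\to0$ as $g\downarrow0$:*

(i) $\langle\chi_N\rangle_{\nu,h}\ge\frac12$ *for all $h$ and all large $N$;*

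(ii) $\Phi_{[r,\infty)}(t,h)\le C+\sup_{r'\ge r}(h'r'-\frac14tr'^2)$ *for $r\ge0$;*

(iii) $\Phi_{[r,L^{-k}]}(t,0)\le CkL^{-4k}-\frac12tr^2+o(1)$ *for $0\le r\le L^{-k}$;*

(iv) $\Phi_{[0,\infty)}(t,0)\ge(ck-C)L^{-4k}-CtL^{-2k}-o(1)$.

The factor $k$ in (iv) is the logarithm in the Coleman–Weinberg potential $\frac12tr^2+r^4\log r$, at $r\approx L^{-k}$. The proposition is proved in Sections 3–5.

*Proof of Theorem 1.1.* Write $\Phi=\Phi_{[0,\infty)}$, and omit $h$ when $h=0$. By (i),
$$\Phi(t,h)=\ell_*^4\big(u(\nu)+\Pi(\nu,h)\big).$$
Each $\Phi_I$ is convex in $t\in\mathbb R$, and $\Phi_{I\cup I'}=\max(\Phi_I,\Phi_{I'})$.

We first choose constants that do not depend on $\varepsilon$.

- By (iv) with one large $k$, there are $t_-\in(0,1]$ and $c_1>0$ with $\Phi\ge c_1$ on $[t_-,2t_-]$.
- Choose $k_1$ so that $CkL^{-4k}\le\frac18t_-L^{-2k-2}$ for $k\ge k_1$, and set $r_0=L^{-k_1}$.
- By (ii), choose $t_+>4t_-$ so that $\Phi_{[r_0,\infty)}\le-2$ on $[\frac12t_+,t_+]$.

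We may assume that $\varepsilon=L^{-k_2}$ with $k_2>k_1$ large. Take $k_{\max}\ge k_2$ so large that (iv) gives $\Phi\ge-\frac18t_-\varepsilon^2$ on $[t_-,t_+]$. Apply (iii) to $[0,\varepsilon]$, and to $[L^{-k-1},L^{-k}]$ for $k_1\le k<k_2$. For small $g$ this gives, on $[t_-,t_+]$,
$$\Phi_{[0,\varepsilon]}\le\varepsilon,\qquad \Phi_{[\varepsilon,r_0]}\le-\tfrac14t_-\varepsilon^2<\Phi. \tag{2.1}$$
Hence $\Phi=\max(\Phi_{\rm d},\Phi_{\rm o})$ there, where $\Phi_{\rm d}=\Phi_{[0,\varepsilon]}$ and $\Phi_{\rm o}=\Phi_{[r_0,\infty)}$.

If $\Phi_{\rm o}(t)=\Phi(t)$, then $t<\frac12t_+$, and convexity gives
$$\Phi'(t-)\le\Phi_{\rm o}'(t-)\le\frac{\Phi_{\rm o}(t_+)-\Phi_{\rm o}(t)}{t_+-t}\le-\frac1{t_+}.$$
If $\Phi_{\rm d}(t)=\Phi(t)$, then $t>2t_-$, and
$$\Phi'(t+)\ge\Phi_{\rm d}'(t+)\ge\frac{\Phi_{\rm d}(t)-\Phi_{\rm d}(t_-)}{t-t_-}\ge-\frac{2\varepsilon}{t_-}\ge-\frac1{2t_+}.$$
Since $\Phi'$ is nondecreasing, no point of the first kind lies to the right of a point of the second kind. The convex functions $\Phi_{\rm o},\Phi_{\rm d}$ are finite, so both sets of points are closed. They cover $[t_-,t_+]$, and therefore meet at a single point $t_*\in[2t_-,\frac12t_+]$.

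At $t_*$, the derivative $\Phi'$ jumps by at least $1/(2t_+)$. The jump is at most a constant, because $-1\le\Phi\le C$ on $[t_-,t_+]$. Let $\nu_t$ correspond to $t_*$. Then $\mathsf E(\nu_t)$ is $aM_*^2$ times this jump, which proves the first claim.

For $t\le t_*$ we have $\Phi_{\rm o}(t)=\Phi(t)$. Some component of $\bar\varphi$ has modulus at least $|\bar\varphi|/\sqrt n$, so $M(\nu)\ge r_0M_*/\sqrt n$.

For the upper bounds, (ii) gives a constant $r_1$ such that $\Phi_{[r_1,\infty)}(t,h)\le-2$ when $h'\le1$. Since $\Phi(t,h)\ge\Phi(t)\ge-1$, it follows that
$$\Phi(t,h)\le\max\big(\Phi_{[0,\varepsilon]}(t)+\varepsilon h',\ \Phi_{[\varepsilon,r_1]}(t)+r_1h'\big).$$
Thus $M(\nu)\le r_1M_*$. For $t>t_*$ we have $\Phi_{[\varepsilon,r_1]}(t)<\Phi(t)$, and so $M(\nu)\le\varepsilon M_*$. Finally, $M_*$ is comparable to $M_g$, and $g\ell_*^{-2}=g^2M_*^2$. ∎

## 3 Renormalisation group method

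Constants are chosen in the order $A_0,\kappa,L,\kappa',A_1,A,A_2,A_3,\alpha$, and then $g$ is taken small. Here $\kappa,\kappa',\alpha$ are small and the others are large. From now on $c,C$ do not depend on $L$ or on later constants. The constant $C'$ may depend on everything chosen before $\alpha$, and $O'(\cdot)$ has the corresponding meaning. At scale $j$ we write $\ell=L^j$. A subscript $+$ refers to scale $j+1$.

### 3.1 Progressive integration

We use the finite range decomposition of [4] (see also [6, Chapter 3]). It provides positive semi-definite kernels $C_j$ on $\mathbb Z^4$, invariant under lattice automorphisms, with
$$(-\Delta)^{-1}=\sum_{j\ge1}C_j,\qquad C_{j;x}=0\ \text{ for }|x|\ge\tfrac12L^j.$$
Let $w_j=\sum_{i\le j}C_i$ and $T_j=\sum_{i>j}C_i$. For $q\in[-\pi,\pi]^4$ and every $m$, their Fourier transforms obey
$$\hat w_j(q)\le C\ell^2,\qquad \hat T_j(q)\le C(m)\,|q|^{-2}(1+\ell|q|)^{-m}. \tag{3.1}$$
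By Parseval's formula, splitting the integral at $|q|=1/\ell$, the nondecreasing sequence $\mathsf B_j=\sum_x(T_{0;x}^2-T_{j;x}^2)$ satisfies
$$\mathsf B_j=(8\pi^2)^{-1}\log\ell+O(1). \tag{3.2}$$

On $\Lambda$, take independent centred Gaussian fields with $n$ independent components: $\zeta_i$ with covariance $C_i$ for $i\le j$, and $\eta_j$ with multiplier $\hat T_j$ on the nonzero Fourier modes and no zero mode. Let $\psi_j=y+\eta_j$, with $y\in\mathbb R^n$ distributed according to Lebesgue measure.

Then $\psi_j+\zeta_j$ is distributed as $\psi_{j-1}$. The distribution of $\varphi=\psi_j+\zeta_1+\dots+\zeta_j$ is a multiple of $e^{-\frac12(\varphi,-\Delta\varphi)}d\varphi$. This multiple shifts the pressure by a constant, which we absorb into $u(\nu)$. Set
$$Z_0(\varphi)=e^{-\sum_x(gp(\varphi_x)+\frac12\nu|\varphi_x|^2)},\qquad Z_{j+1}=\mathbb E\theta Z_j,$$
where $\theta F(\psi)=F(\psi+\zeta_{j+1})$. The partition function at $h=0$ is $\int\mathbb EZ_j(y+\eta_j)\,dy$.

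### 3.2 Local field polynomials

Fields may be complex. The product $y\cdot y'$ is bilinear, $\tau=y\cdot y$, and $|y|$ is the Hermitian norm. Let $\mathcal Q$ be the space of complex $\mathsf G$-invariant quartic forms, normed by the supremum over the complex unit sphere. For $P\in\mathcal Q$ and $\mu,z\in\mathbb C$, let
$$\mathsf V_x=P(\psi_x)+\tfrac12\mu\,\tau(\psi_x)+\tfrac12z\,\psi_x\cdot(-\Delta\psi)_x .$$
For any local polynomial $F$ and set of sites $X$, write $F(X)=\sum_{x\in X}F_x$.

Let $\Delta_T=\sum_{x,x',i}T_{x-x'}\,\partial^2/\partial\psi^i_x\partial\psi^i_{x'}$, and define the Wick ordering ${:}F{:}_j=e^{-\frac12\Delta_{T_j}}F$. Then $\mathbb E\theta\,{:}F{:}_j={:}F{:}_{j+1}$. The potential at scale $j$ is $V={:}\mathsf V{:}_j$. By irreducibility $\operatorname{tr}P''$ is a multiple of $\tau$, so $V-\mathsf V$ is a combination of $\tau$ and $1$.

### 3.3 Renormalisation group coordinates

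**Polymers.** Partition $\Lambda$ into *blocks*, which are cubes of side $\ell$. A *polymer* is a union of blocks, and $|X|$ is its number of blocks. Two blocks *touch* if their $\ell^\infty$ distance is at most $1$, and this defines connectedness. A *small set* is a connected polymer with $|X|\le16$. The *closure* $\bar X$ is the smallest scale-$(j+1)$ polymer containing $X$.

A connected $X$ can be traversed by a walk through at most $2|X|$ blocks. Cutting this walk into pieces of length $L$ gives $|\bar X|\le16(1+2|X|/L)$. So, for large $L$,
$$|\bar X|\le0.95\,|X|\qquad(X\text{ connected},\ |X|\ge17). \tag{3.3}$$

**Norms.** Let $\nabla^k\psi$ be the array of all $k$-th differences, and define
$$|\psi|_{X,k}^2=\ell^{2k-2}\sum_{x\in X}|\nabla^k\psi_x|^2,\qquad[\psi]_X^2=\sum_{k=2}^{12}|\psi|_{X,k}^2,\qquad\|\psi\|_X^2=\max_{b\subset X}\sum_{k=0}^{12}|\psi|_{b,k}^2,$$
where $b$ runs over blocks. The *strip* of $X$ is $\{\|\operatorname{Im}\psi\|_X<1\}$.

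The lattice Sobolev inequality [11, Part I] states that $\max_b|f|^2\le C\sum_{k\le4}\ell^{2k-4}\sum_b|\nabla^kf|^2$. It implies that $\ell^{k+1}|\nabla^k\psi_x|\le C\|\psi\|_b$ for $k\le4$ and $x$ within four steps of $b$.

A nonnegative quadratic form $F$ in standard Gaussian variables, with eigenvalues at most $\frac14$, obeys $\mathbb Ee^F\le e^{2\mathbb EF}$. Hence (3.1) gives, for $\xi=\zeta_{j+1}$ or $\xi=\eta_j$ and large $N$,
$$\mathbb E\|\xi\|_b^{18}\le C,\qquad\mathbb Ee^{8\kappa[\xi]_X^2}\le e^{|X|},\qquad\mathbb Ee^{4\kappa'\sum_{b\subset X}\|\zeta_{j+1}\|_b^2}\le e^{|X|}. \tag{3.4}$$

**Weights.** For real $\bar P\in\mathcal Q$, let $\lambda(\bar P)$ be its minimum on the real unit sphere. Call $\bar P$ a *reference form* if
$$|\bar P|\le A_0g,\qquad\lambda=\lambda(\bar P)\ge(g/\alpha)^2.$$
Given a reference form, set $r(y)=\ell^2\bar P(\operatorname{Re}y)^{1/2}$ and
$$\sigma(X,\psi)=\ell^{-4}\sum_{x\in X}r(\psi_x),\qquad r^*(X,\psi)=\max_{x\in X}r(\psi_x),\qquad\rho(X,\psi)=g^{1/2}(1+\|\psi\|_X),$$
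$$\omega=\rho\,(r^*+\rho),\qquad W=e^{-\sigma+\kappa[\psi]^2},\qquad\gamma=1+\sigma+[\psi]^2 .$$
The weight $\omega$ measures the change in $V$ under a fluctuation of unit size. It is small wherever $e^{-V}$ is not, even when $\lambda$ has order $g^2$.

**States.** A *state* at scale $j$, relative to $\bar P$, is a triple $(\mathsf V,Q,R)$ of the following kind. The couplings obey
$$|P-\bar P|\le\lambda/100,\qquad\ell^2|\mu|\le2g,\qquad|z|\le A_1g. \tag{3.5}$$
For connected $X$, the functions $Q(X,\psi)$ and $R(X,\psi)$ are analytic in the strip and $\mathsf G$-invariant. They depend only on the field within $\ell^\infty$ distance $1$ of $X$, and are covariant under lattice automorphisms that preserve the blocks. Also, $Q(X)$ is a polynomial of degree at most $6$ that vanishes unless $X$ is small. In the strip,
$$|Q(X)|\le A_2A^{-|X|}\omega(X)^2,\qquad|R(X)|\le A_3A^{-|X|}\omega(X)^3W(X). \tag{3.6}$$

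Put $K(X)=e^{-V(X)}Q(X)+R(X)$ for connected $X$. Extend $K$ to all polymers as a product over components, with $K(\varnothing)=1$, and define
$$e^{-V}\circ K=\sum_Xe^{-V(\Lambda\setminus X)}K(X).$$

### 3.4 The main theorem

**Theorem 3.1.** *Let $(\mathsf V,Q,R)$ be a state at scale $j\le N-2$ relative to $\bar P$. Let $\bar P_+$ be a reference form with $|\bar P_+-\bar P|\le\lambda/100$. There are $(\mathsf V_+,Q_+,R_+)$ and $\delta u\in\mathbb C$ such that*
$$\mathbb E\theta(e^{-V}\circ K)=e^{-\delta u|\Lambda|}\,(e^{-V_+}\circ K_+), \tag{3.7}$$
*with the following properties.*

(a) *$Q_+,R_+$ meet the requirements for a state at scale $j+1$ relative to $\bar P_+$, with an extra factor $2^{-|X|}e^{-\sigma_+(X)}$ in the bound on $R_+$.*

(b) $|P_+-P|+\ell^2|\mu_+-\mu|+|z_+-z|+\ell^4|\delta u|\le C'g^2$.

(c) *Up to an additive constant,*
$$V_+(\Lambda)-\sum_UQ_+(U)=\mathbb E\theta\Big(V(\Lambda)-\sum_XQ(X)\Big)-\tfrac12\operatorname{Var}\big(\theta V(\Lambda)\big)+\mathsf V^{\rm err}(\Lambda),$$
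*where $\mathsf V^{\rm err}$ has couplings with $|P^{\rm err}|+|z^{\rm err}|\le C'g^3$.*

*The map is analytic, preserves reality, and does not depend on the reference forms. The quantities $Q_+(U),R_+(U)$ are determined by data inside $U$, and $\mathsf V_+,\delta u$ by $\mathsf V$ and data on small sets.*

The proof is in Section 5. The last sentence shows that the couplings do not depend on $N$.

### 3.5 Flow of coupling constants

Let $\bar P_j=g\,p_{g\mathsf B_j}$, and take $A_0=1+2\sup_{s\le s_*}|p_s|$. By Lemma A.1, $\min_{|y|=1}p_s$ crosses zero at $s_*$, with slope bounded away from $0$ and $-\infty$.

Let $j_*$ be the last scale with $\lambda(\bar P_j)\ge(g/\alpha)^2$, and set $\ell_*=L^{j_*}$. By (3.2), $j_*\le C/g$, and $\ell_*$ is comparable to $e^{8\pi^2s_*/g}$. Moreover, for fixed $k\ge1$ and small $g$,
$$ck-C'\le\big(\lambda(\bar P_{j_*-k})-\lambda(\bar P_{j_*})\big)/g^2,\qquad ck-C'\le\Theta_k\le C'k, \tag{3.8}$$
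where
$$\Theta_k=\alpha^{-2}-\lambda(\bar P_{j_*+k})/g^2>0.$$
We set $\Theta_0=0$.

At scale $0$ take $Q=R=0$, $P_0=gp$ and $z_0=0$. Then $Z_0=e^{-u_0|\Lambda|}(e^{-V_0}\circ K_0)$, where $\mu_0=\nu+O(g)$, and $\mu_0,u_0$ are affine in $\nu$. Iteration of Theorem 3.1 gives $Z_j=e^{-u_j|\Lambda|}(e^{-V_j}\circ K_j)$ as long as (3.5) holds.

**Lemma 3.2.** *For $j\le j_*$ there are real numbers $\nu_j,a_j$ such that, for complex $\nu$ in the disc $\mathbb D_j=\{|\nu-\nu_j|\le g/(a_j\ell^2)\}$, the iteration yields a state at scale $j$ relative to $\bar P_j$, with*
$$|P_j-\bar P_j|\le C'g^2,\qquad|z_j|\le\tfrac12A_1g,\qquad|\mu_j-a_j(\nu-\nu_j)|\le C'g^2\ell^{-2}. \tag{3.9}$$
*Here $a_0=1$, $\nu_0=O(g)$, $a_{j+1}=a_j(1+O'(g))$ and $\nu_{j+1}=\nu_j+O'(g^2\ell^{-2})$. Also $|\partial_\nu^2u_j|\le C'/g$ on $\mathbb D_j$.*

*Proof.* We use induction on $j$.

*The mass.* Suppose that the last bound in (3.9) holds with constant $C''$. By Theorem 3.1(b),
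$$e(\nu)=\mu_{j+1}-a_j(\nu-\nu_j)$$
is analytic on $\mathbb D_j$ and bounded by $(C''+C')g^2\ell^{-2}$. Define $a_{j+1},\nu_{j+1}$ by absorbing the first-order Taylor polynomial of $e$ at $\nu_j$. Cauchy's estimate gives the stated increments, and shows that $\mathbb D_{j+1}$ lies in the disc $\mathbb D_j$ shrunk by the factor $2L^{-2}$. On that disc the Taylor remainder is at most $5L^{-4}(C''+C')g^2\ell^{-2}$. This reproduces the bound with $C''=C'$.

Since $j\le C/g$, both $a_j$ and $1/a_j$ are $O'(1)$. On $\mathbb D_j$ we have $L^{2i}|\mu_i|\le C'(gL^{i-j}+g^2)$ for $i\le j$, and hence
$$\sum_{i\le j}L^{2i}|\mu_i|\le C'g. \tag{3.10}$$
Each increment $\delta u_i$ is $O'(g^2L^{-4i})$ on $\mathbb D_i$, so its second derivative is $O'(1)$ on $\mathbb D_{i+1}$. Summing gives the bound on $\partial_\nu^2u_j$.

*The marginal couplings.* Consider the polynomial
$$F_j=e^{\frac12\Delta_{T_j}}\Big(V_j(\Lambda)-\sum_XQ_j(X)\Big).$$
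Let $|\Lambda|P_j^\#$ be its quartic part on constant fields, and let
$$z_j^\#=-\frac1{8|\Lambda|}\sum_{x,x'}|x-x'|^2\frac{\partial^2F_j}{\partial\psi^1_x\partial\psi^1_{x'}}(0).$$
The term $V_j$ contributes exactly $P_j$ and $z_j$. By (3.6) and Cauchy's estimate, $Q_j$ contributes $O'(g^2)$.

By Theorem 3.1(c) and Wick's formula, up to a constant and the contribution of $\mathsf V^{\rm err}$,
$$F_{j+1}-F_j=-\frac12\sum_{k\ge1}\frac1{k!}\Big\langle\partial^k\mathsf V_j(\Lambda),\big(T_j^{\otimes k}-T_{j+1}^{\otimes k}\big)\partial^k\mathsf V_j(\Lambda)\Big\rangle .$$
On constant fields, the quartic part of the right side comes from $k=1$ and $k=2$. The term $k=1$ gives $-4\hat C_{j+1}(0)\mu_jP_j$ per site. Therefore
$$P_{j+1}^\#=P_j^\#-\tfrac14(\mathsf B_{j+1}-\mathsf B_j)\operatorname{tr}(P_j''^2)+O'(g\ell^2|\mu_j|+g^3). \tag{3.11}$$

For $z^\#$, the term $k=1$ has multiplier $(\mu_j+z_j\widehat{(-\Delta)})^2\hat C_{j+1}$, and contributes $O'(g\ell^2|\mu_j|)$. The quadratic part of the term $k=2$ is a multiple of $\sum_x\tau(\psi_x)$, and contributes nothing. The term $k=3$ involves only $P_j$, and contributes at most $CL^6g^2$. Thus
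$$|z^\#_{j+1}-z^\#_j|\le CL^6g^2+O'(g\ell^2|\mu_j|+g^3). \tag{3.12}$$

By (1.1), $\bar P_j$ obeys the recursion in (3.11) with error $O'(g^3)$. There are at most $C/g$ steps. So (3.10) and Gronwall's inequality give $|P_j^\#-\bar P_j|\le C'g^2$. Summing (3.12) gives $|z_j|\le\frac12A_1g$, for $A_1$ a large multiple of $L^6$. Finally, $C'$ does not depend on $\alpha$, so $C'g^2\le\lambda(\bar P_j)/100$ for small $\alpha$. This verifies (3.5). ∎

### 3.6 Proof of Proposition 2.1

Let $\nu_*=\nu_{j_*}$, $a=a_{j_*}$ and $\mathcal N=|\Lambda|\ell_*^{-4}$. Fix $k_0$ large, depending on $k_{\max}$ and $t_+$, and put $j_0=j_*-k_0$.

By Lemma 3.2, the values of $\nu$ with $t\in[t_-,t_+]$ lie in $\mathbb D_{j_0}$. For these values,
$$\mu_{j_0}=(t+o(1))\,g\ell_*^{-2},\qquad u_{j_0}=u(\nu)+o(\ell_*^{-4}),$$
with $u$ affine. Write $\psi=\psi_{j_0}$. Let $\mathbb M$ be the joint distribution of the fields of Section 3.1, weighted by $e^{u(\nu)|\Lambda|}Z_0(\varphi)$.

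**Step 1: the cutoff.** Let $\mathcal E$ be the event
$$|\Lambda|^{-1}\sum_x|\psi_x-\bar\varphi|^4\le gM_*^4,$$
and let $\chi_N(\varphi)$ be its conditional probability given $\varphi$. This does not depend on $\nu$ or $h$.

Given $\varphi$, the field $\psi-\bar\varphi$ is Gaussian. Its mean is obtained from $\varphi-\bar\varphi$ by the multiplier $\hat T_{j_0}/\hat T_0$. Its covariance is at most $\hat T_{j_0}$ on the nonzero modes, and is $\hat w_{j_0}(0)$ on the zero mode.

Gaussian domination [14] holds on even tori for every single-site potential. It states that
$$\langle e^{(\varphi,f)}\rangle_{\nu,h}\le e^{\frac12(f,(-\Delta)^{-1}f)}\qquad\text{when }\textstyle\sum_xf_x=0.$$
So, for large $N$, each component of $\psi_x-\bar\varphi$ is sub-Gaussian with variance parameter $CL^{-2j_0}$. By Markov's inequality, $\mathcal E$ fails with probability at most $CgL^{4k_0}$. This proves (i).

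**Step 2: a stabilised flow.** For $0\le k\le k_{\max}$, let
$$\mathcal W_k(X)=\sum_{x\in X}{:}\,\Theta_kg^2\tau(\psi_x)^2-\tfrac12\mu_{j_0}\tau(\psi_x)\,{:}_{j_0},\qquad\mathbb M_k=e^{-\mathcal W_k(\Lambda)}\,\mathbb M .$$
Multiplying $Z_{j_0}$ by $e^{-\mathcal W_k(\Lambda)}$ replaces $(V,Q,R)$ by $(V+\mathcal W_k,Q,e^{-\mathcal W_k}R)$. The new mass coupling is zero.

Use the reference forms $\bar P_i'=\bar P_i+\Theta_kg^2\tau^2$ for $j_0\le i\le j_*+k$. By (3.8) and the choice of $k_0$, we have $\bar P_{j_0}\le\bar P_{j_0}'\le2\bar P_{j_0}$. By Lemma 4.1(a), $|e^{-\mathcal W_k(X)}|\le2^{|X|}e^{\sigma(X)/2}$ in the strip. The extra factor in Theorem 3.1(a) absorbs both this bound and the change of $\sigma$. So the new triple is a state relative to $\bar P'_{j_0}$.

Now apply Theorem 3.1 another $k_0+k$ times. The dimensionless mass remains $o(g)$, and $z$ changes by $o(g)$. By (3.11), $P_i^\#-\bar P_i'$ changes by $o(g^2)$. Thus (3.5) persists, for $\alpha$ chosen small independently of $k,k_0$. The constant $u_i$ changes by $o(\ell_*^{-4})$.

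We arrive at a real state $(\mathsf V',Q',R')$ at scale $j=j_*+k$. With $Z'=e^{-V'}\circ K'$,
$$\mathbb M_k(1)=e^{o(\mathcal N)}\int\mathbb EZ'(y+\eta_j)\,dy .$$

**Step 3: upper bounds.** By Lemmas 4.1(c) and 4.2, every real state at a scale $j\ge1$ obeys
$$|e^{-V}\circ K|\le\exp\Big(C'|\Lambda|\ell^{-4}-\tfrac12\sigma(\Lambda,\psi)+2\kappa[\psi]_\Lambda^2\Big) \tag{3.13}$$
for real $\psi$. Moreover $\sigma(\Lambda,\psi)\ge g\ell^{-2}|\Lambda||\bar\psi|^2$. Integrating over $y$ and using (3.4), we obtain for large $N$
$$\mathbb M_k(1)\le\exp\big(\mathcal N(C'L^{-4k}+o(1))\big). \tag{3.14}$$

Let $\mathsf Y=|\bar\varphi|/M_*$. On $\mathcal E$, the field $\psi/M_*$ is within $g^{1/4}$ of $\bar\varphi/M_*$ in the normalised $\ell^4$ norm. Hence, on $\mathcal E$,
$$\mathcal W_0(\Lambda)\le\mathcal N(1-\tfrac14t\mathsf Y^2),$$
and
$$\mathcal W_k(\Lambda)=\mathcal N\big(\Theta_k\mathsf Y^4-\tfrac12t\mathsf Y^2+o(1)\big)\quad\text{if }\mathsf Y\le1 .$$
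Since $\mathbb M=e^{\mathcal W_k(\Lambda)}\mathbb M_k$, (3.14) and (3.8) give (ii) and (iii).

**Step 4: the lower bound.** Let $k\ge1$ and $j=j_*+k$, so that $\lambda(\bar P_j')=(g/\alpha)^2$. Choose $y_0$ in a minimising direction of $\bar P'_j$, with $|y_0|=\alpha^{1/2}L^{-k}M_*$. Then $r(y_0)=1$.

Let $\mathcal H$ be the event that $\ell|y-y_0|\le1$ and $\|\eta_j\|_b\le C$ for all blocks $b$. By (3.4), we can choose $C$ so that each block condition has probability at least $\frac12$. The Gaussian correlation inequality [25] states that symmetric convex events are positively correlated. So all block conditions hold with probability at least $2^{-|\Lambda|/\ell^4}$.

On $\mathcal H$, Lemma 4.1(a) gives $r^*\le2$ and $\omega\le C\alpha^{1/2}$. Therefore
$$|V'(b)|\le C,\qquad|e^{V'(X)}K'(X)|\le(C/A)^{|X|}.$$
By [19], the logarithm of a polymer partition function with activities this small is bounded in modulus by the number of blocks. Hence $Z'\ge e^{-C|\Lambda|/\ell^4}$ on $\mathcal H$, and
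$$\mathbb M_k(\mathcal H)\ge\exp\big(-\mathcal N(CL^{-4k}+o(1))\big). \tag{3.15}$$

The field $\xi=\psi_{j_0}-\psi_j$ has covariance $w_j-w_{j_0}$. By (3.1), the event $\sum_x|\xi_x|^2>g^{1/2}M_*^2|\Lambda|$ has Gaussian probability at most $\exp(-g^{-1/3}\mathcal N)$ for small $g$. Apply (3.13) to the stabilised state at scale $j_0$, integrate over $y$, and use the Cauchy–Schwarz inequality. This shows that the event has $\mathbb M_k$-measure at most $\exp(-g^{-1/4}\mathcal N)$. So it can be removed from $\mathcal H$ in (3.15).

On what remains, $|\Lambda|^{-1}\sum_x|\psi_x|^2=(1+o(1))|y_0|^2$. Jensen's inequality for the quartic term then gives
$$\mathcal W_k(\Lambda)\ge\mathcal N\big(\alpha^2\Theta_kL^{-4k}-\tfrac12\alpha tL^{-2k}-o(1)\big).$$
Together with (3.15), (3.8) and (i), this proves (iv). ∎

## 4 Estimates for the new norm

Throughout this section, $\bar P$ and $\bar P_+$ are as in Theorem 3.1. In particular $\frac12\bar P\le\bar P_+\le2\bar P$ on $\mathbb R^n$.

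### 4.1 The weights

**Lemma 4.1.** (a) *For real $y,v$, we have $g\ell^2|y|^2\le\alpha r(y)$ and $|\nabla\bar P(y)|^2\le Cg|y|^2\bar P(y)$. Also*
$$|r(y+v)-r(y)|\le Cg^{1/2}\ell^2(|y|+|v|)|v|\le\tfrac1{10}r(y)+C\alpha\ell^2|v|^2 .$$

(b) *$\omega(X,\psi)\le Cg(1+\|\psi\|_X)^3$. For real $\zeta$, $\omega(X,\psi+\zeta)\le C\omega(X,\psi)(1+\|\zeta\|_X)^3$.*

(c) *If $j\ge1$ and $\psi$ is in the strip, then $\rho^2\le C\alpha\gamma$ and $\omega\le C\alpha^{1/2}\gamma^{3/2}$.*

(d) *Let $X\subset U$ be polymers at scales $j$ and $j+1$. Then $\|\psi\|_X\le CL^{-1}\|\psi\|_{U,+}$. Moreover,*
$$\omega(X,\psi)+\omega(X,L\psi)\le C\omega_+(U,\psi),$$
*and $\omega(X,\psi)\le CL^{-2}\omega_+(U,\psi)$ when $\|\psi\|_{U,+}\ge cL$.*

*Proof.* (a) The first inequality follows from $\lambda^{1/2}\ge g/\alpha$. The second is Glaeser's inequality [16]. Indeed, for a step of length $s\le|y|$ against the gradient, positivity gives
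$$0\le\bar P(y)-s|\nabla\bar P(y)|+Cg|y|^2s^2,$$
and we take $s=(\bar P(y)/A_0g)^{1/2}/|y|$. Thus $|\nabla\bar P^{1/2}|\le Cg^{1/2}|y|$, which gives the bound on the difference. For the last inequality, use
$$g^{1/2}|y||v|\le\epsilon\lambda^{1/2}|y|^2+\epsilon^{-1}\alpha|v|^2$$
with a small constant $\epsilon$, together with $g^{1/2}\le\alpha$.

(b) This follows from (a) and the Sobolev inequality.

(c) On a block $b$, write $\operatorname{Re}\psi$ as an affine field $f$ plus a remainder of size at most $C\ell^{-1}[\psi]_b$. The function $\bar P(f_x)$ is a nonnegative polynomial in $x$ of degree at most $4$. Its maximum on $b$ is therefore at most $C$ times its average. It follows that $\max_br(f_x)\le C\sigma(b,f)$.

Two applications of (a) now give $r^*\le C\gamma$. The same decomposition gives $\|\psi\|_b^2\le C(|\psi|_{b,0}^2+[\psi]_b^2)$. Then $\rho^2\le C\alpha\gamma$ by (a).

(d) For $k\le4$, the Sobolev inequality at scale $j+1$ gives $|\psi|_{b,k}\le CL^{-k-1}\|\psi\|_{U,+}$. For $k\ge5$, the definition gives $|\psi|_{b,k}\le L^{1-k}\|\psi\|_{U,+}$. The claims about $\omega$ follow from these bounds and from $r\le2L^{-2}r_+$. ∎

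### 4.2 Stability

For a scale-$j$ polymer $X$, define
$$G(X,\psi)=e^{CL^{-4}|X|-4\sigma_+(X,\psi)+\frac12\kappa[\psi]_{X,+}^2},\qquad J(X,\zeta)=e^{2\kappa[\zeta]_X^2+\kappa'\sum_{b\subset X}\|\zeta\|_b^2}.$$
Here $\sigma_+$ and $[\cdot]_+$ are sums over the sites of $X$. Both $G$ and $J$ are products over blocks, and $\mathbb EJ(X,\zeta_{j+1})^2\le e^{|X|}$ by (3.4).

**Lemma 4.2.** *Let $\mathsf V$ obey (3.5), and let $\mathsf V_+$ obey Theorem 3.1(b). Let $\psi$ be in the scale-$(j+1)$ strip of $\bar X$, and let $\zeta$ be real. Then*
$$|e^{-V_+(X,\psi)}|\le G(X,\psi),\qquad|e^{-V(X,\psi+\zeta)}|\le G(X,\psi)J(X,\zeta),$$
$$W(X,\psi+\zeta)\le G(X,\psi)J(X,\zeta).$$
*If $j\ge1$, then also $|e^{-V(X)}|\le C^{|X|}W(X)$ in the scale-$j$ strip.*

*Proof.* Both $P$ and $P_+$ are within $\lambda(\bar P_+)/25$ of $\bar P_+$. For real $y,v$, each therefore obeys
$$\operatorname{Re}P(y+iv)\ge\tfrac12\bar P_+(y)-Cg(|y|^2+|v|^2)|v|^2 .$$
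In the strip $\ell_+|v|\le C$. The quadratic and constant terms of $V$ and $V_+$ have coefficients $O'(g)$ in scale-$(j+1)$ units. So by Lemma 4.1(a), for either potential,
$$\ell_+^4\operatorname{Re}V_x\ge\tfrac12r_+^2-C'\alpha r_+-C'g(1+\ell_+^6|\Delta\psi_x|^2)\ge5r_+-C-C'g\ell_+^6|\Delta\psi_x|^2 .$$
Sum over $x$. This gives the first bound, and the same argument at scale $j$ gives the last. For the second bound, apply the inequality to $\psi+\zeta$ and use Lemma 4.1(a) to remove $\zeta$ from $r_+$.

The third bound follows from Lemma 4.1(a), together with $\sigma\ge\frac12L^2\sigma_+$ and $[\psi]_X^2\le L^{-2}[\psi]_{X,+}^2$. ∎

### 4.3 Localisation

Let $D_i$ be the symmetric difference in direction $i$. Let $D_{ik}=D_iD_k$ for $i\ne k$, and let $D_{ii}$ be the second difference, so that $\Delta=\sum_iD_{ii}$. Let $\mathcal V$ be the span of the local polynomials
$$1,\quad\tau,\quad D_i\tau,\quad D_{ik}\tau,\quad\psi\cdot D_{ik}\psi,\quad P(\psi)\ \ (P\in\mathcal Q).$$
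We say that an element of $\mathcal V$ has *size* $\epsilon$ if the coefficient of each monomial with $m$ fields and $m'$ differences is at most $\epsilon\ell^{m+m'-4}$.

**Lemma 4.3.** *Let $X$ be a small set. Let $F$ be $\mathsf G$-invariant and analytic, with $|F|\le1$ on $\|\psi\|_X<1$. There is $\operatorname{Loc}_XF\in\mathcal V$ of size $C$, linear in $F$ and covariant under lattice automorphisms, with the following property. Let $F^\circ=F-(\operatorname{Loc}_XF)(X)$ and $s=\|\psi\|_{\bar X,+}$. Then the Taylor polynomial of $F^\circ$ of degree $4$ at $0$ is bounded by $CL^{-5}(1+s)^4$, and*
$$|F^\circ(\psi)|\le CL^{-5}(1+s)^6\qquad\text{for }s\le cL .$$

*Proof.* The function $F$ is even, since $-1\in\mathsf G$. By irreducibility, its Hessian at $0$ is $\beta\otimes\mathrm{Id}$, where $\beta$ is a symmetric bilinear form on scalar fields. We impose three conditions on $F^\circ$:

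- it vanishes at $0$;
- its quartic Taylor term vanishes on constant fields;
- its Hessian vanishes on pairs of polynomial fields of total degree at most $2$.

The first two conditions fix the constant and the quartic form. The numbers $\beta(1,1)$, $\beta(1,x_i)$, $\beta(x_i,x_k)$, $\beta(1,x_ix_k)$ then determine, successively, the coefficients of $\tau$, $D_i\tau$, $D_{ik}\tau$, $\psi\cdot D_{ik}\psi$. Uniqueness gives linearity and covariance, and Cauchy's estimate gives the size.

Expand $\psi$ by Newton's forward difference formula at a point of $X$:
$$\psi=\psi^{(0)}+\psi^{(1)}+\psi^{(2)}+\psi^{(3)},$$
where $\psi^{(m)}$ is a polynomial of degree $m$ for $m\le2$, and $\psi^{(3)}$ is the remainder. As in Lemma 4.1(d), $\|\psi^{(m)}\|_X\le CL^{-1-m}s$. For $m=3$ this uses summation of $\nabla^3\psi$ along paths of length $C\ell$.

In the quadratic term of $F^\circ$, only pairs with $m+m'\ge3$ survive. In the quartic term, at least one argument is $\psi-\psi^{(0)}$. Each case gives a factor $L^{-5}$. If $s\le cL$, then $\|\psi\|_X\le\frac12$, and the terms of degree at least $6$ sum to at most $CL^{-6}s^6$. ∎

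## 5 Proof of Theorem 3.1

Write $\zeta=\zeta_{j+1}$. Below, $U$ is a scale-$(j+1)$ polymer and $\psi$ lies in its strip. We will take $\alpha$ so small that $A_3\alpha^{1/2}\le1$. With this understood, *the constants $C'$ in Sections 5.1–5.3 do not depend on $A_3$*, except where $A_3$ is displayed.

### 5.1 Definition of the map

For small sets $X$, put
$$\mathcal L_X^Q=\operatorname{Loc}_X\mathbb E\theta Q(X),\qquad\mathcal L_X^R=\operatorname{Loc}_X\mathbb E\theta R(X),\qquad\mathcal L_X=\mathcal L_X^Q+\mathcal L_X^R .$$
By (3.4), (3.6) and Lemmas 4.1(b) and 4.3, the first two have sizes $CA_2A^{-|X|}g^2$ and $CA_3A^{-|X|}g^3$.

The sum $\sum_{X\supset b}\mathcal L_X$ does not depend on the block $b$, and is invariant under reflections and permutations of the coordinates. It can therefore be written as
$$\sum_{X\supset b}\mathcal L_X=\mathcal L-\delta u+\mathrm{const}\cdot\Delta\tau,\qquad\mathcal L={:}\mathsf L{:}_{j+1},$$
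with $\mathsf L$ of the same form as $\mathsf V$. Define $\mathsf V_+=\mathsf V-\mathsf L$. This gives (b).

A tilde denotes replacement of the quartic part $P(\psi_x)$ of an element of $\mathcal V$ by
$$P(\psi_x)\big/\big(1+g\ell^2\tau(\psi_x)\big).$$
In the strip, the denominator has real part at least $\frac12(1+g\ell^2|\psi_x|^2)$. For small sets $Y$, let
$$f(Y)=-\tilde{\mathcal L}_Y(Y)+\mathbb 1_{|Y|=1}\tilde{\mathcal L}(Y).$$
Then
$$\sum_Yf(Y)=\delta u|\Lambda|,\qquad|f(Y)|\le C'\min(\rho^2,\rho^4). \tag{5.1}$$
Removing the tildes changes $f(Y)$ by at most $C'\rho^6\le C'\omega^3$.

For scale-$j$ blocks $b$, let $\delta I(b)=\theta e^{-V(b)}-e^{-V_+(b)}$. Multiply $\mathbb E\theta(e^{-V}\circ K)$ by
$$e^{\delta u|\Lambda|}=\prod_Y\big(1+(e^{f(Y)}-1)\big),$$
write $\theta e^{-V(b)}=e^{-V_+(b)}+\delta I(b)$, and expand. This gives (3.7), with
$$K_+(U)=\sum_{X,S,\mathcal Y}e^{-V_+(U\setminus(X\cup S))}\prod_{Y\in\mathcal Y}(e^{f(Y)}-1)\;\mathbb E\Big[\theta K(X)\prod_{b\subset S}\delta I(b)\Big]. \tag{5.2}$$
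The sum is over disjoint polymers $X,S$ and families $\mathcal Y$ of small sets, such that the closure of $X\cup S\cup\bigcup\mathcal Y$ is $U$. The finite range of $C_{j+1}$ implies that $K_+$ factorises over components. Locality, symmetry and analyticity are inherited from (5.2). From now on $U$ is connected.

Let $\delta V(b)=\theta V(b)-\mathbb E\theta V(b)$. The gradient bound in Lemma 4.1(a), together with (3.5), gives
$$|\delta V(b)|\le C'\omega(b,\psi)(1+\|\zeta\|_b)^4, \tag{5.3}$$
with a constant independent of $A$ and $A_2$. Define
$$Q_+(U)=\sum_{X\text{ small}:\,\bar X=U}\big(\mathbb E\theta Q(X)-\mathcal L_X^Q(X)\big)+\frac12\sum_{b,b':\,\overline{b\cup b'}=U}\mathbb E\big[\delta V(b)\delta V(b')\big], \tag{5.4}$$
and $R_+=K_+-e^{-V_+}Q_+$. Then $Q_+$ has degree at most $6$ and is supported on small sets. Summing (5.4) over $U$ gives (c), with $\mathsf V^{\rm err}$ arising from $\mathcal L^R$. It remains to prove the bounds in (a).

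### 5.2 The polynomial part

Let $F=\mathbb E\theta Q(X)$. By Lemma 4.1(b), $|F|\le CA_2A^{-|X|}\omega^2$ in the scale-$j$ strip. Apply Lemma 4.3, and use $\rho_+^4\le\omega_+^2$. The part of $F-\mathcal L_X^Q(X)$ of degree at most $4$ is then bounded by $CL^{-5}A_2A^{-|X|}\omega_+(U)^2$.

The part of $F$ of degree at most $4$ is bounded by $CA_2A^{-|X|}\rho^4$. So the sextic part $F_6$ also obeys $|F_6|\le CA_2A^{-|X|}\omega^2$ in the scale-$j$ strip. For small $c$, the field $cL\psi$ lies in that strip. By homogeneity and Lemma 4.1(d),
$$|F_6(\psi)|=(cL)^{-6}|F_6(cL\psi)|\le CL^{-6}A_2A^{-|X|}\omega_+(U)^2 .$$

There are at most $CL^4$ small sets with closure $U$, and each has $|X|\ge|U|$. The last sum in (5.4) is bounded by (5.3). Thus
$$|Q_+(U)|\le(CL^{-1}A_2+C')A^{-|U|}\omega_+(U)^2,$$
with $C'$ independent of $A_2$. The required bound follows by choosing $L$ and then $A_2$ large.

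### 5.3 Terms of higher order

Our target for $R_+$ is $|R_+(U)|\le A_3\Omega(U)$, where
$$\Omega(U)=(2A)^{-|U|}\,\omega_+(U)^3\,e^{-2\sigma_+(U)+\kappa[\psi]_{U,+}^2}.$$

Each term of (5.2) corresponds to a collection of *pieces*. The blocks of $S$ are pieces of order $1$. The components of $X$ and the members of $\mathcal Y$ are pieces of order $2$. We will use the inequality
$$|e^{-w}-e^{-w'}|\le|w-w'|\max(|e^{-w}|,|e^{-w'}|), \tag{5.5}$$
and its analogues for higher Taylor remainders.

By (3.6), (5.1), (5.3), (5.5) and Lemmas 4.1–4.2, the factor belonging to a piece $Z$ of order $o$ is at most
$$C'A^{-|Z|}\,\omega_+(\bar Z)^o\,\gamma_+(\bar Z)^C(1+\|\zeta\|_Z)^C$$
times $G(Z,\psi)J(Z,\zeta)$ for a piece of $X$ or $S$, or times $e^{|f(Z)|}$ for a member of $\mathcal Y$. The factor $e^{-V_+}$ in (5.2) is bounded by $G$ on the remaining blocks. So the factors $G$ multiply to exactly $G(U,\psi)$.

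Consider a collection of total order at least $3$. Keep three factors $\omega_+$, and bound every other one by $C\alpha^{1/2}\gamma_+^{3/2}$. At most $CL^4$ pieces meet any scale-$(j+1)$ block. Hence all powers of $\gamma_+$ and $1+\|\zeta\|$ are bounded by a factor $C'$ per piece, times
$$e^{\sigma_+(U)+\frac14\kappa[\psi]_{U,+}^2}\,J(U,\zeta).$$
By (5.1) and Lemma 4.1(c), $\prod_Ye^{|f(Y)|}\le e^{C'\alpha(|U|+\gamma_+(U))}$. Also $\mathbb EJ(U,\zeta)^2\le e^{L^4|U|}$.

Since $|U|\le\sum_Z|\bar Z|$, the term is therefore at most
$$\Omega(U)\,\alpha^{-3/2}e^{-|U|}\prod_Z\alpha^{o(Z)/2}\,v(Z),\qquad v(Z)=C'A^{-|Z|}\big(Ce^{L^4}A\big)^{|\bar Z|}.$$
At most $C^m$ connected polymers with $m$ blocks contain a given block. So (3.3) gives $\sum_{Z\subset U}v(Z)\le C'|U|$, once $A$ is large depending on $L$.

The sum of the products over all collections is dominated, as a power series in $\alpha^{1/2}$, by $\exp(C'(\alpha^{1/2}+\alpha)|U|)$. Choose $\alpha_0$ with $C'(\alpha_0^{1/2}+\alpha_0)=1$. For $\alpha\le\alpha_0$, the terms of degree at least $3$ sum to at most $(\alpha/\alpha_0)^{3/2}e^{|U|}$. Hence the collections of order at least $3$ contribute at most $C'\Omega(U)$.

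Four types of collection remain: one block, two blocks, one set $Y$, and one component $X$. Note that
$$\theta V(b)-V_+(b)=\delta V(b)+\mathcal L(b),\qquad\mathbb E\,\delta V(b)=0.$$
Taylor expansion therefore permits the following replacements:
$$\mathbb E\,\delta I(b)\ \to\ e^{-V_+(b)}\big(\tfrac12\mathbb E[\delta V(b)^2]-\mathcal L(b)\big),$$
$$\mathbb E[\delta I(b)\delta I(b')]\ \to\ e^{-V_+(b\cup b')}\,\mathbb E[\delta V(b)\delta V(b')],$$
$$e^{f(Y)}-1\ \to\ -\mathcal L_Y(Y)+\mathbb 1_{|Y|=1}\mathcal L(Y),$$
$$\mathbb E\theta K(X)\ \to\ e^{-V_+(X)}\mathbb E\theta Q(X)+\mathbb E\theta R(X).$$
Each error carries at least three factors $\omega_+$ and involves only small $U$. By the estimates just used, these errors total at most $C'\Omega(U)$.

The terms $\mathcal L(b)$ cancel. Comparison with (5.4) leaves
$$R_+(U)=\sum_{X\text{ connected}:\,\bar X=U}\Big(e^{-V_+(U\setminus X)}\mathbb E\theta R(X)-\mathbb 1_{X\text{ small}}\,e^{-V_+(U)}\mathcal L_X^R(X)\Big)+O'(\Omega(U)). \tag{5.6}$$

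### 5.4 Contraction

By Lemmas 4.1(b) and 4.2, (3.4), and the Cauchy–Schwarz inequality,
$$\big|e^{-V_+(U\setminus X)}\mathbb E\theta R(X)\big|\le A_3(C/A)^{|X|}\,\omega(X,\psi)^3\,G(U,\psi). \tag{5.7}$$
By (3.3), the sets with $|X|\ge17$ contribute to (5.6) at most
$$A_3\Omega(U)\,L^4\sum_{m\ge17}(CA^{-0.05})^m\le\tfrac14A_3\Omega(U),$$
for large $A$.

Now let $X$ be small, and set $s=\|\psi\|_{U,+}$. We claim that its summand in (5.6) is at most $CL^{-5}A_3\Omega(U)$.

If $s\ge cL$, we bound the two terms separately. By (5.7) and Lemma 4.1(d), the first is at most $CL^{-6}A_3\Omega(U)$. The second obeys the same bound, because
$$|\mathcal L_X^R(X)|\le CA_3A^{-|X|}g^3(s/L)^4\le CL^{-6}A_3A^{-|X|}\rho_+^6,$$
and $\rho_+^6\le\omega_+^3$.

If $s\le cL$, then $\|\psi\|_X\le\frac12$, so $e^{V_+(X)}=1+O'(g)$. The summand equals
$$e^{-V_+(U)}\big(e^{V_+(X)}\mathbb E\theta R(X)-\mathcal L_X^R(X)\big).$$
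By Lemma 4.3, the bracket is at most
$$\big(CL^{-5}+C'g\big)A_3A^{-|X|}g^3(1+s)^6\le CL^{-5}A_3A^{-|X|}\omega_+^3 .$$
With Lemma 4.2, this proves the claim.

Summing over the at most $CL^4$ small sets with closure $U$, we obtain
$$|R_+(U)|\le\big(CL^{-1}A_3+\tfrac14A_3+C'\big)\Omega(U).$$
This is at most $A_3\Omega(U)$ for large $L$ and $A_3=4C'$. The proof of Theorem 3.1, and hence of Theorem 1.1, is complete. ∎

## A The one-loop flow

**Lemma A.1.** *If $s_*<\infty$, then $p_s$ extends beyond $s_*$. For all $s$ near $s_*$ and all unit vectors $y$, we have $-C\le\partial_sp_s(y)\le-c$.*

*Proof.* For $s\le s_*$ we have $0\le p_s\le p$, so the solution is bounded and extends. By uniqueness for (1.1), $p_{s_*}\ne0$.

The flow preserves $\mathsf G$-invariance, so $\operatorname{tr}p_{s_*}''(y)=\mathsf c|y|^2$ for some $\mathsf c$. The spherical average of this Laplacian is a positive multiple of the spherical average of $p_{s_*}$, which is positive. Hence $\mathsf c>0$, and $\operatorname{tr}(p_{s_*}''(y)^2)\ge\mathsf c^2/n$ for every unit vector $y$. The claim follows by continuity in $s$. ∎

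*Proof of Corollary 1.2.* Only scalar matrices commute with the signed permutations of $\mathbb R^n$. The same holds for the action of $O(m)\times O(m)$ on matrices. So it suffices to show that $s_*<\infty$. In both cases $v\neq0$, and we set $x=u/v$.

(a) Here
$$p''=u(|y|^2+2yy^T)+3v\operatorname{diag}(y_i^2),$$
and $p$ is positive if and only if $u+v>0$ and $nu+v>0$. Equation (1.1) becomes
$$\dot u=-(n+8)u^2-6uv,\qquad\dot v=-12uv-9v^2,$$
so that
$$\dot x=vx\big(3-(n-4)x\big).$$
If $u<0$, then $v>0$ and $x\in(-1/n,0)$. In this case $x$ decreases towards $-1/n$, at a rate at least $c|v|$. If $v<0$ and $3v<(n-4)u$, then $x<-1$. In this case $x$ increases towards $-1$, at a rate at least $c|v|$.

(b) By symmetry we may take $y$ diagonal, with entries $y_i$. The Hessian of $\frac14\operatorname{tr}(y^Tyy^Ty)$ then has the eigenvalues $3y_i^2$, and $y_i^2+y_k^2\pm y_iy_k$ for $i<k$. This gives
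$$\dot u=-(m^2+8)u^2-(4m+2)uv-3v^2,\qquad\dot v=-12uv-(2m+4)v^2,$$
so that
$$\dot x=-v\big((m^2-4)x^2+(2m-2)x+3\big).$$
For $m\ge3$ the quadratic has negative discriminant. Positivity of $p$ means $x>-1/m$ if $v>0$, and $x<-1$ if $v<0$. Again $x$ moves towards the boundary at a rate at least $c|v|$.

In every case, $x$ stays bounded while $p_s$ is positive. Thus $|\dot v|\le Cv^2$, and $|v|\ge c/(1+s)$. This function is not integrable, so $x$ reaches the boundary in finite time. ∎
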